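# The Gradient Expansion in Density Functional Theory at Positive Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the second-order gradient expansion of Density Functional Theory for quantum electrons with Coulomb interaction in three dimensions, at every temperature $T>0$ and for densities below a constant times $\min(T,T^3)$. For a slowly varying periodic density with $N$ electrons, the exact Mermin functional is the sum of the Hartree energy, the Local Density Approximation and a square-gradient term proportional to $N^{1/3}$, up to an error $O(\log N)$. The proof gives an expansion of the quantum electron gas which converges uniformly in the volume. It also shows that the uniform gas has a smooth free energy and an integrable static response.

## 1. Introduction

Density Functional Theory replaces the many-electron problem by the minimization of a universal functional of the density [17, 24, 22]. Most approximations to this functional start from its behavior at slowly varying densities, for which Hohenberg and Kohn [17] proposed the *gradient expansion*

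$$F(\rho)\approx\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy+\int f(\rho)+\int g(\rho)|\nabla\rho|^2.\tag{1}$$

The first two terms form the Local Density Approximation (LDA). The third underlies the generalized gradient approximations [23, 25], including those used at positive temperature for hot dense matter [27]. It has been derived by partial resummations of perturbation theory, and its status is still debated [2, 26].

Lewin, Lieb and Seiringer [21] justified the LDA at zero temperature, with an error $O(N^{11/12})$ for the densities $\rho(N^{-1/3}x)$. They asked for a proof that the next term is a gradient correction of order $N^{1/3}$. Their method divides space into cells, and the surface energy of a single cut already exceeds this order. For the kinetic energy alone, see [29].

We solve this problem for weakly coupled electrons at positive temperature. Let $F_T$ be the Mermin functional on a torus of side $L$, and let $\rho$ be a smooth positive function on the unit torus, small compared with $\min(T,T^3)$. We prove that

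$$F_T\big(\rho(\cdot/L)\big)=L^5D(\rho)+L^3\int f_T(\rho)+L\int g_T(\rho)|\nabla\rho|^2+O(\log L),\tag{2}$$

where $D$ is the Hartree energy and $N=L^3\int\rho$. The temperature, the charge and Planck's constant stay fixed as $L\to\infty$. The interaction is the full Coulomb potential and the particles are fermions. To our knowledge, (2) is the first proof of (1) for interacting electrons. The problem at $T=0$ remains open.

The main obstacle is the lack of a convergent expansion for the quantum Coulomb gas. Classical plasmas were treated by Brydges and Federbush [5] and, for Jellium, by Imbrie [18]. Their proofs rely on exponential screening. In a quantum plasma the fluctuations of the particles act as dipoles, whose non-integrable interaction is not expected to be screened [1, 6]. Brydges and Keller [6] studied this effect in a simplified model. Earlier results on the full theory concern thermodynamic limits or use charge symmetry, as in [12], and the low density expansions are formal; see the review [7].

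We treat the static part of the electric potential following [5, 18]. What remains is a dipole gas with complex, position-dependent activities. Homogeneous dipole gases have been controlled by renormalization group methods [13, 8, 4, 9], in which the dielectric constant is tuned. We use their polymers, large field weights and finite range decompositions. Our new ingredient is to compare the flow with an exactly solvable Gaussian flow which is corrected at every scale. This requires neither tuning nor translation invariance.

Section 2 contains the definitions and the results. The estimate on dipole gases, which is of independent interest, is proved in Section 3. We apply it to electrons in Section 4.

## 2. Main results

### 2.1. The Mermin functional

Let $\mathbb T_L=(\mathbb R/L\mathbb Z)^3$. The periodic Coulomb potential is defined by $-\Delta G_L=4\pi(\delta_0-L^{-3})$ and $G_L(x)-|x|^{-1}\to0$ as $x\to0$. For $N$ electrons with $q$ spin states we consider

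$$H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{j<k}G_L(x_j-x_k)\qquad\text{on }\bigwedge^NL^2(\mathbb T_L,\mathbb C^q).$$

For $\int\rho=N$, the *Mermin functional* is

$$F_T(\rho):=\inf\big\{\operatorname{Tr}H_N\Gamma+T\operatorname{Tr}\Gamma\log\Gamma\ :\ \Gamma\ge0,\ \operatorname{Tr}\Gamma=1,\ \rho_\Gamma=\rho\big\},$$

where $\Gamma$ has finite energy and $\rho_\Gamma$ is its one-particle density. This functional is convex. We write $D(\rho)=\frac12\iint G_L(x-y)\rho(x)\rho(y)\,dx\,dy$.

### 2.2. The Uniform Electron Gas

**Theorem 1 (Uniform Electron Gas).** *There is $c=c(q)>0$ and, for every $T>0$, a $C^\infty$ function $f_T$ on $(0,c\min(T,T^3))$ with the following properties. Let $L\in\mathbb N$ be large and let $\rho=N/L^3$ stay in a compact subset of this interval. Then*

$$\big|F_T(\rho)-D(\rho)-L^3f_T(\rho)\big|\le C\log L.\tag{3}$$

*If $u_1,u_2$ are bounded by $1$ and supported in unit balls at distance $d$, then*

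$$\left|\frac{\partial^2}{\partial s_1\partial s_2}\log\operatorname{Tr}\exp\Big(-\frac{H_N}T+\sum_{j=1}^N(s_1u_1+s_2u_2)(x_j)\Big)\Big|_{s=0}\right|\le\frac C{(1+d)^5}.\tag{4}$$

*The constant $C$ depends only on $q$, $T$ and the compact set.*

Thus there is no phase transition in the density in this region. Moreover the static response is integrable uniformly in the volume, although the interaction is not.

### 2.3. The gradient expansion

**Theorem 2 (Gradient expansion).** *There is a $C^\infty$ function $g_T$ on the same interval such that the following holds. For every $\Theta>1$ there is $c_\Theta=c_\Theta(q)\in(0,c]$ such that, if $\rho\in C^\infty(\mathbb T_1)$ takes its values in $[\rho_-,\rho_+]$ with*

$$0<\rho_+<\Theta\rho_-,\qquad \rho_+<c_\Theta\min(T,T^3),$$

*then $\rho_L=\rho(\cdot/L)$ satisfies*

$$\boxed{\ \left|F_T(\rho_L)-D(\rho_L)-L^3\int_{\mathbb T_1}f_T(\rho)-L\int_{\mathbb T_1}g_T(\rho)|\nabla\rho|^2\right|\le C\log L\ }\tag{5}$$

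*for all integers $L\ge L_0$ with $L^3\int\rho\in\mathbb N$. For fixed $q,T,\Theta,\rho_\pm$, the constants $C$ and $L_0$ are uniform on bounded subsets of $C^\infty(\mathbb T_1)$.*

The oscillation of $\rho$ need not be small. The theorem applies to every smooth positive profile at high temperature, and to small multiples of it at any given temperature.

**Remark 1 (The coefficients).** Our proof expresses $f_T$ and $g_T$ through convergent series, which we do not evaluate. A formal Debye–Hückel computation suggests that $g_T(\rho)\sim\sqrt{T/\pi}\,\rho^{-3/2}/192$ as $\rho\to0$. This is neither proved nor used here.

**Remark 2 (The setting).** We work on the torus so that the density can be bounded from below. The screening length diverges in the tails of an integrable density on $\mathbb R^3$, and we do not treat that case.

## 3. A uniform estimate for dipole gases

### 3.1. Polymers and activities

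Let $\Lambda$ be a torus of integer side $n\ge10$. A *block* $B$ is a closed unit cube with integer corners. A *polymer* $X$ is a union of blocks, $|X|$ is their number, and $X^*$ is the open $\frac14$-neighborhood of $X$ in the maximum norm. Disjoint polymers are at distance at least $1$. We fix $\kappa$ so large that

$$\sum_{X\supset B,\ X\text{ connected}}(100/\kappa)^{|X|}\le\frac1{100}.$$

A function $K$ on connected polymers is extended to all polymers by taking the product over components, with $K(\emptyset)=1$. The formulas

$$Z_Y=\sum_{X\subset Y}K(X),\qquad K(U)=\sum_{Y\subset U}(-1)^{|U|-|Y|}Z_Y$$

identify such functions with the families $Z$ which are multiplicative over disjoint polymers. We call $K$ the *Möbius transform* of $Z$, and write $Z=Z^K$. We will use three facts.

**(F1)** If $|K(X)|\le\kappa^{-|X|}$, the cluster expansion of $\log Z_Y$ converges and $|\log Z_Y|\le|Y|$ [20].

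**(F2)** If $\mathcal F$ is holomorphic on the polydisc $\{|z_B|<z_1,\ B\subset U\}$ with $z_1>1$, the Möbius transform of $Y\mapsto\mathcal F(\mathbb 1_Y)$ at $U$ is bounded by $(2/z_1)^{|U|}\sup|\mathcal F|$. Indeed, $\sum_Y(-1)^{|Y|}\mathcal F(z\mathbb 1_Y)$ vanishes whenever one $z_B$ does, and Schwarz's lemma applies.

**(F3)** A centered Gaussian vector with covariance $\mathcal C\le\frac14$ satisfies $\mathbb E\,e^{\|\cdot\|^2}\le e^{2\operatorname{Tr}\mathcal C}$.

Let $\mathfrak h$ be the space of functions in $L^2(\mathbb R/\mathbb Z,\mathbb R^3)$ with zero mean. Its variable $t$ will be the imaginary time. Time translations act on $\mathfrak h$ and have no nonzero invariant vector. For $A\in H^2(X^*,\mathfrak h_{\mathbb C})$ we set

$$\|A\|_X=\max_{B\subset X}\|A\|_{H^2(B^*)},\qquad\Omega(X,A)=\exp\int_{X^*}\big(|A|^2+|\nabla A|^2+|\nabla^2A|^2\big).$$

An *activity* is a family of functions $K(X,A)$, indexed by connected $X$, which are holomorphic on $\{\|\operatorname{Im}A\|_X<1\}$, invariant under time translations, and such that

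$$\|K\|:=\sup_{X,A}\kappa^{|X|}\frac{|K(X,A)|}{\Omega(X,A)}<\infty.$$

As in [15], choose a radial $\varpi\in C_c^\infty(\{|x|<\frac14\})$ with $\widehat\varpi\ge0$ and $\int_0^\infty\varpi(x/l)\,l^{-2}dl=(4\pi|x|)^{-1}$. Let $\Phi_{l_1,l_2}(t,x)$ be the Gaussian field with zero mean in $t$ and covariance

$$(-\partial_t^2)^{-1}\otimes\int_{l_1}^{l_2}\varpi\big((x-y)/l\big)\,l^{-2}dl,$$

periodized on $\Lambda$. We put $A_{l_1,l_2}=\lambda\nabla\Phi_{l_1,l_2}$, where $\lambda>0$ is a small constant. This gradient also makes sense for $l_2=\infty$. It has range $l_2/4$. Its spatial covariance has a symbol bounded by $C\lambda^2$, and by $C\lambda^2(1+|k|)^{-8}$ if $l_1\ge1$. With

$$A_R(x):=R^{-3/2}A(x/R),$$

the field $A_{Rl_1,Rl_2}$ on $\Lambda$ has the law of $(A_{l_1,l_2})_R$, the latter field being taken on $\Lambda/R$.

**Theorem 3 (Dipole gases).** *There are constants $R\in\mathbb N$ and $\lambda,r>0$ such that the following holds. Let $n=n_*R^J$ with an integer $n_*\ge10$ and $J\ge J_0(n_*)$. For $\|K\|<r$,*

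$$\mathbb E\,Z^K_\Lambda(A_{1,\infty})=\exp\Big(\sum_{j=1}^J\ \sum_{U\subset\Lambda/R^j\text{ connected}}c_j(U)+c_*\Big),\tag{6}$$

*where $c_j(U)$ and $c_*$ are holomorphic in $K$, $|c_j(U)|\le\kappa^{-2|U|}$ and $|c_*|\le C(n_*)$.*

*The number $c_j(U)$ is computed from the $K(X)$ with $X\subset R^jU$, by a rule which commutes with the lattice symmetries and does not involve $n$ when $R^jU$ has diameter less than $n/3$.*

We choose first $R$ large, then $\lambda$ small, then $r$ small. In this section, constants depending on $R$ are written $C_R$.

### 3.2. One renormalization step

Let $\zeta=A_{1,R}$. For $X\subset\Lambda$, let $\bar X$ be the smallest polymer of $\Lambda/R$ with $X\subset R\bar X$.

**Lemma 1.** *We have $\|A_R\|_X\le CR^{-3/2}\|A\|_{\bar X}$, and $|\bar X|\le8+16|X|/R$ if $X$ is connected. Moreover,*

$$\mathbb E\,\Omega(X,A_R+\zeta)\le2^{|\bar X|}\Omega(\bar X,A),\qquad\mathbb E\,\Omega(X,\zeta)^2\le2^{|X|}.\tag{7}$$

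*Proof.* The first bound follows from scaling and $H^2\subset L^\infty\cap W^{1,6}$. A connected $X$ is visited by a walk through at most $2|X|$ successively touching blocks, and $R$ consecutive ones lie in at most $8$ large blocks. This gives the second bound.

Let $\theta=1-\min(1,\frac12\operatorname{dist}(\cdot,X^*))^2$ and let $X^+$ be its support. Then $\theta+|\nabla\theta|^2\le1$. Write $\zeta=\nabla\Phi$ with $\Phi=\lambda\Phi_{1,R}$. Integrating the cross term by parts, as in [8], we get

$$\int\theta|A_R+\zeta|^2\le\int_{X^+}\big(|A_R|^2+|\nabla A_R|^2\big)+C\int_{X^+}\big(|\Phi|^2+|\nabla\Phi|^2\big).$$

Using $|x+y|^2\le2|x|^2+2|y|^2$ for the derivatives, we find

$$\log\Omega(X,A_R+\zeta)\le\int_{X^+/R}\big(|A|^2+3R^{-2}|\nabla A|^2+2R^{-4}|\nabla^2A|^2\big)+C\|\Phi\|^2_{H^3(X^+)}.$$

Since $X^+/R\subset\bar X^*$, both bounds in (7) follow from (F3) for small $\lambda$. ∎

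For $Y\subset\Lambda/R$ define

$$\widetilde Z_Y(A)=\mathbb E\,Z^K_{RY}(A_R+\zeta),\qquad Z'_Y(A)=\widetilde Z_Y(A)/\widetilde Z_Y(0).$$

These families are multiplicative, because $\zeta$ has range $R/4$. Let $\mathcal RK$ be the Möbius transform of $Z'$, and let $c$ be that of $\log\widetilde Z_Y(0)$. By additivity, $c$ vanishes on disconnected polymers.

**Lemma 2.** *On a ball $\|K\|<1/C_R$, the maps $\mathcal R$ and $c$ are holomorphic, and*

$$|\mathcal RK(U,A)|\le\kappa^{-2|U|}\Omega(U,A),\qquad|c(U)|\le\kappa^{-2|U|}.\tag{8}$$

*Proof.* Put $z_1=8e\kappa^2$ and $z_0=8\kappa z_1$, and assume $z_0^{16/R}\le2$. Multiply each $K(X)$, with $X\subset RU$ connected, by $\prod_{B\subset\bar X}z_B$, where $|z_B|<z_0$. This factor is at most $z_0^82^{|X|}$. If $R^3z_0^8\|K\|\le1$, the modified $Z_{RU}$ is therefore bounded by $2^{|U|}\Omega(RU,\cdot)$. By (7), the modified $\widetilde Z_U$, which we call $\mathcal F(z,A)$, is bounded by $4^{|U|}\Omega(U,A)$. The same holds for every subpolymer of $U$, and $\mathcal F(\mathbb 1_Y,A)=\widetilde Z_Y(A)$.

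For $|z_B|<z_1$, (F2) shows that the Möbius transform of $Y\mapsto\mathcal F(z\mathbb 1_Y,0)$ satisfies the hypothesis of (F1). Hence $|\log\mathcal F(z,0)|\le|U|$. Applying (F2) to $\mathcal F(z,A)/\mathcal F(z,0)$ and to $\log\mathcal F(z,0)$ gives (8). These bounds and pointwise holomorphy imply holomorphy in norm. ∎

We have $\mathcal R0=0$. Let $\mathcal L=D\mathcal R(0)$. Let $\mathcal Q$ be the space of activities which are supported on single blocks and are quadratic forms in $A$.

**Lemma 3.** *For every $K$ there is $Q\in\mathcal Q$ with $\|Q\|\le C\|K\|$ and $\|\mathcal LK-Q\|\le CR^{-1}\|K\|$. If $K$ is supported on the polymers containing a given block, then $\|\mathcal LK\|\le CR^{-3}\|K\|$.*

*Proof.* Let $\|K\|=1$ and $k_X(A)=\mathbb E\,K(X,A+\zeta)$. Then

$$\mathcal LK(U,A)=\sum_{\bar X=U,\ X\text{ connected}}\big(k_X(A_R)-k_X(0)\big).$$

By Lemma 1, the terms with $|X|>R$ contribute at most

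$$2R^3\sum_{X\supset B,\ |X|>R}(2\kappa)^{8+16|X|/R}\kappa^{-|X|}\le CR^32^{-R}$$

to the norm. In the other terms $|U|\le8$.

The second bound in (7) gives $|k_X(A)|\le(2/\kappa)^{|X|}\exp(2|X|\|A\|_X^2)$. The linear Taylor term of $k_X$ at $0$ is invariant under time translations, so it vanishes. Let $p_X$ be the quadratic term. Cauchy's estimates give $|p_X(A)|\le(15/\kappa)^{|X|}\|A\|_X^2$ and

$$|k_X(A)-k_X(0)-p_X(A)|\le C(15/\kappa)^{|X|}\|A\|_X^3\,e^{2|X|\|A\|_X^2}.$$

(For $\|A\|_X\ge\frac12$, bound the three terms separately.) Evaluate at $A_R$. Each quadratic term gains a factor $R^{-3}$ and each remainder a factor $R^{-9/2}$. All the growth in $A$ is bounded by $C\Omega(U,A)$, since $|X|\le R$.

There are $CR^3$ positions for a polymer of given shape, so the remainders add up to $CR^{-3/2}$. If $|U|\ge2$, then $X$ must touch the boundary of a large block, which has $CR^2$ neighboring blocks. These quadratic terms add up to $CR^{-1}$. The quadratic terms with $|U|=1$ define $Q$. Under the support condition there is no sum over positions. ∎

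### 3.3. Gaussian flows

Let $Q_i\in\mathcal Q$ be given on $\Lambda/R^i$, for $1\le i\le j$. For a field $A$ on $\Lambda/R^j$, put $A^{(j)}=A$ and $A^{(i)}=(A^{(i+1)})_R+\zeta_i$, with independent copies $\zeta_i$ of $\zeta$. Consider

$$\mathbb E\exp\sum_{i=1}^j\ \sum_{B\subset R^{j-i}Y}Q_i(B,A^{(i)}),\tag{9}$$

divided by its value at $A=0$. This is multiplicative in $Y$. Let $\mathcal G_j(Q_1,\dots,Q_j)$ be its Möbius transform.

**Lemma 4.** *There is $r_1>0$, independent of $j$, such that $\mathcal G_j$ is holomorphic and $\|\mathcal G_j\|\le1$ for $\sum_i\|Q_i\|<r_1$. Moreover $Z^{\mathcal G_j}_Y$ is the exponential of a quadratic form bounded by $\log\Omega(Y,\cdot)$.*

*Proof.* In (9) take $Y=U$, and multiply the terms lying in $R^{j-i}B'$ by $z_{B'}$, where $B'\subset U$ and $|z_{B'}|<2\kappa$. Generate the $\zeta_i$ from one standard Gaussian $\xi$. Then

$$A^{(i)}=A_{R^{j-i}}+\mathcal T_i\xi,$$

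and $\mathcal T_i\xi$ has the law of $A_{1,R^{j-i}}$. So $\mathcal T_i$ is a Hilbert–Schmidt operator into $H^2$, with operator norm bounded uniformly in $i$ and $j$. By scaling,

$$\sum_{B\subset R^{j-i}U}\|A_{R^{j-i}}\|^2_{H^2(B^*)}\le8\|A\|^2_{H^2(U^*)}.$$

The exponent is thus a complex quadratic form in $(A,\xi)$, of norm at most $Cr_1$ and of trace class in $\xi$. The Gaussian integral is a determinant, which cancels in the ratio, times the exponential of a Schur complement of norm at most $2Cr_1$. For small $r_1$ the ratio is bounded by $\Omega(U,A)$, and (F2) concludes. ∎

### 3.4. Proof of Theorem 3

By construction,

$$\mathcal R\mathcal G_j(Q_1,\dots,Q_j)=\mathcal G_{j+1}(Q_1,\dots,Q_j,0).$$

Also $\mathcal G_j(0)=0$, and the derivative of $\mathcal G_j$ at $0$ in its last variable is the identity. Cauchy's estimates give

$$\mathcal G_{j+1}=\mathcal R\mathcal G_j+Q_{j+1}+O\Big(\|Q_{j+1}\|\sum_i\|Q_i\|\Big),\qquad\|D\mathcal R(K)-\mathcal L\|\le C_R\|K\|.\tag{10}$$

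Set $K_j=\mathcal R^jK$ and $\mathcal G_0=0$. Choose $Q_{j+1}$ by applying Lemma 3 to $K_j-\mathcal G_j$. We claim that

$$d_j:=\|K_j-\mathcal G_j\|\le2^{-j}\|K\|.$$

If this holds up to $j$, then $\sum_{i\le j+1}\|Q_i\|$, $\|\mathcal G_j\|$ and $\|K_j\|$ are all at most $C\|K\|$. Hence $K_{j+1}$ is defined, and (10) gives

$$d_{j+1}\le\big(CR^{-1}+C_R\|K\|\big)d_j\le\tfrac12d_j.$$

This proves the claim.

Let $c_j$ be the function $c$ associated with $K_{j-1}$. Integrating one scale at a time yields (6), with $e^{c_*}=\mathbb E\,Z^{K_J}_{\Lambda/R^J}(A_{1,\infty})$. Replacing $K_J$ by $\mathcal G_J$ changes this expectation by at most $C(n_*)2^{-J}$. By Lemma 4, the result is the inverse square root of a Fredholm determinant, with modulus between $e^{-n_*^3}$ and $e^{n_*^3}$ for small $\lambda$. For large $J$ the logarithm $c_*$ therefore exists and has bounded real part. After halving $r$ it is bounded, by the Borel–Carathéodory inequality. The locality and symmetry statements are clear from the definition of $\mathcal R$. ∎

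We record one more consequence of Lemma 3 and (10). If $\dot K$ is supported on the polymers containing $B$, then $D\mathcal R(K_j)\dot K$ is supported on those containing $\bar B$, and

$$\|D\mathcal R(K_j)\dot K\|\le R^{-11/4}\|\dot K\|.\tag{11}$$

## 4. Proof of Theorems 1 and 2

We first expand the free energy of electrons in a slowly varying background. The short range part of the interaction is treated by a Mayer series in Section 4.2, and the static field is integrated out in Sections 4.3 and 4.4. Theorem 3 handles the rest in Section 4.5. We pass to a prescribed density in Section 4.6.

### 4.1. Electrons in a slowly varying background

Fix $\Theta>1$ and an interval of densities $\mathcal I=(\rho_0,\Theta\rho_0)$. Let $M$ be large and $\delta$ small, and put $\ell_0=M\sqrt{T/(4\pi\rho_0)}$. Let $\chi$ be a fixed smooth radial probability density, rescaled to have support of radius $\delta\ell_0$. By Newton's theorem,

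$$v=|x|^{-1}-\chi*\chi*|x|^{-1}$$

is non-negative and has range $2\delta\ell_0$. Let $D^\sharp$ be the Hartree energy of $G^\sharp=G_L-v$. Then $G^\sharp(0)$ is independent of $L$, and $D^\sharp(\nu)=D(\chi*\nu)$ for neutral $\nu$. For $\int b=N$, and with $\mu=\sum_j\delta_{x_j}$, define

$$e^{\Psi(b,u)}=\operatorname{Tr}\exp\Big\{-\frac1T\Big(\sum_j-\Delta_{x_j}+\sum_{j<k}v(x_j-x_k)+D^\sharp(\mu-b)\Big)+\int u\,d(\mu-b)\Big\}.$$

For functions on $\mathbb T_L$, we write $w=\mathcal O(L^{-a})$ if $L^aw(L\,\cdot)$ is bounded in $C^\infty(\mathbb T_1)$. We call $w$ *slowly varying* if $w=\mathcal O(1)$.

**Proposition 1.** *One can choose $M,\delta$, depending only on $\Theta$ and $q$, such that the following holds when $\rho_0/\min(T,T^3)$ is small enough. There are $\eta>0$, a smooth function $\mathsf u$ on $\mathcal I$, and smooth functions $\mathsf p,\mathsf p_{ik}$ on $\mathcal I\times(-\eta,\eta)$ such that*

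$$\Psi\big(b,\mathsf u(b)+\sigma\big)=\int\mathsf p(w)+\sum_{i,k=1}^2\int\mathsf p_{ik}(w)\nabla w_i\cdot\nabla w_k+O(\log L)\tag{12}$$

*for large $L\in\mathbb N$ and slowly varying $w=(b,\sigma)$, with values in a compact subset of $\mathcal I\times(-\eta,\eta)$ and $\int b\in\mathbb N$.*

*One may differentiate (12) in $\sigma$, in a slowly varying direction. The errors involve finitely many derivatives of the profiles. The density $\rho_b$ of the Gibbs state at $\sigma=0$ is slowly varying.*

To prove this, write $L=\ell n$ with $\ell\in[\ell_0,2\ell_0]$ and $n=n_*R^J$. This is always possible with $10\le n_*\le10R$, and our bounds will be uniform in $\ell$. Until the end of Section 4.5 we take $\ell$ as unit of length and $T$ as unit of energy. The kinetic energy becomes $-\tau^2\Delta$ and the Coulomb potential $\varepsilon/(4\pi|x|)$, where

$$\tau^2=\frac1{T\ell^2},\qquad\varepsilon=\frac{4\pi}{T\ell}\le C\sqrt{\rho_0/T^3},\qquad\frac{\tau^2}\varepsilon\le C\sqrt{\rho_0/T}.$$

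In these units $\chi$ has radius between $\delta/2$ and $\delta$, and $\int v\le C\varepsilon\delta^2$. We put $m^2=\varepsilon b$ and let $w=(b,\sigma)$ range over the convex open set

$$\mathcal D=\big\{M^2<m^2<4\Theta M^2,\ \ \|\nabla m^2\|_{C^9}<\eta,\ \ \|\sigma\|_\infty<\eta\big\}\subset C^{10}\times L^\infty.$$

Fix $s_0$ such that $(16/s_0)^k\le\frac r4\kappa^{-k}$ for all $k\ge1$, and put $s=4\kappa s_0$. The other parameters are chosen in the following order:

$$M\text{ large};\qquad\delta\text{ small};\qquad\varepsilon\text{ and }\tau^2/\varepsilon\text{ small};\qquad\eta\text{ small};\qquad n\text{ large}.$$

In Sections 4.2–4.4, constants $C,c$ without subscripts depend only on $\Theta$ and $q$.

### 4.2. The short range gas

A loop $\omega$ of length $|\omega|=k\in\mathbb N$ is a closed path $[0,k]\to\Lambda$. We write $\omega_t=\sum_{j=0}^{k-1}\delta_{\omega(t+j)}$ and identify $\omega$ with the measure $\int_0^1\omega_t\,dt$, which has mass $k$. For a vector field $a(t,x)$ of period $1$ in $t$, let

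$$a(\omega)=\int_0^ka(t,\omega(t))\circ d\omega(t),\qquad[a]^2=\max_B\int_0^1\|a(t)\|^2_{C^1(B)}dt,$$

with the Stratonovich integral.

By Ginibre's formula [14], the grand canonical Fermi gas with interaction $v$ and external potential $-u$ is a gas of loops. Their pair interaction is $\mathcal U(\omega,\omega')=\int_0^1\langle v*\omega_t,\omega'_t\rangle dt\ge0$, and their weight is

$$\nu_u(d\omega)=q\sum_{k\ge1}\frac{(-1)^{k-1}}k\int_\Lambda dx\,\mathbb W^k_x(d\omega)\,e^{\langle u,\omega\rangle-\mathcal U(\omega)}.$$

Here $\mathbb W_x^k$ is the unnormalized bridge measure of $\tau^2\Delta$ from $x$ to $x$. The self-interaction $\mathcal U(\omega)\ge0$ vanishes for $k=1$.

We write the Mayer series of the logarithm of the partition function as $\int\Pi_u(d\gamma)$. This is an integral over clusters $\gamma=(\omega_1,\dots,\omega_j)$, with $\Pi_u$ equal to $\nu_u^{\otimes j}/j!$ times the Ursell function. The length $|\gamma|$, the measure $\gamma(dx)$ and $a(\gamma)$ are sums over the loops. The blocks within distance $\frac1{10}$ of $\gamma$ form a connected polymer $X(\gamma)$.

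**Lemma 5.** *If $e^u\le CM^2\tau^3/\varepsilon$, then for every $a\neq0$*

$$\int|\Pi_u|(d\gamma)\,s^{|\gamma|+|X(\gamma)|}\exp\Big(\frac{2|a(\gamma)|}{\tau[a]}\Big)\gamma(dx)\le\frac{CM^2}\varepsilon\,dx.\tag{13}$$

*The part with $|\gamma|\ge2$ gains a factor $CM^2\delta^2$. The part with $|\gamma|=1$ gains a factor $C\tau$ if the diameter of the loop is inserted.*

*Proof.* Cut a bridge of length $k$ in two and run the second half backwards. Each half has a bounded density with respect to Brownian motion.

For Brownian motion, count the blocks approached during each unit time interval, and call the total $\mathcal N$. By the Markov property and Gaussian tails, $\mathbb E\,e^{y\mathcal N}\le C_y^k$ for every $y$, uniformly in $\tau\le1$. The stochastic integral is a martingale with quadratic variation at most $C\tau^2[a]^2\mathcal N$, plus a drift at most $C\tau^2[a]\mathcal N$. A continuous martingale satisfies $\mathbb E\,e^{\mathcal M}\le(\mathbb E\,e^{2\langle\mathcal M\rangle})^{1/2}$.

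By Hölder's inequality, the weight in (13) of one loop therefore has $\mathbb W^k_x$-integral at most $C^k\tau^{-3}$, for any origin of time. For $k=1$, inserting the diameter gives an additional factor $C\tau$.

Let $\widehat\nu$ be $|\nu_u|$ times this weight. Rooting the loops at time $t$, we obtain

$$\int\widehat\nu(d\omega)\,e^{2|\omega|}\omega_t(dx)\le\tau^{-3}\sum_{k\ge1}\big(CM^2\tau^3/\varepsilon\big)^kdx\le\frac{CM^2}\varepsilon dx.$$

The terms $k\ge2$ gain a factor smaller than $\delta^2$. It follows that

$$\int\widehat\nu(d\omega')\,e^{|\omega'|}\,\mathcal U(\omega,\omega')\le CM^2\delta^2|\omega|\le|\omega|.$$

For a repulsive interaction, this is the hypothesis of [28, Theorem 1]. That theorem states that the Mayer series converges, and that the clusters of at least two loops attached to a given $\omega$ have total absolute weight at most $\exp(CM^2\delta^2|\omega|)-1$. The lemma follows. ∎

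The lemma also holds in $\mathbb R^3$. There, for constant $u$, the density $\varrho(u)$ of the gas and its derivative both equal $q(4\pi\tau^2)^{-3/2}e^u(1+O(M^2\delta^2))$. We define $\mathsf u$ as the inverse function of $\varrho$. In the original units it does not depend on $\ell$. From now on $u=\mathsf u(b)+\sigma$.

### 4.3. The sine-Gordon representation

Let $\mu_t$ be the sum of the $\omega_t$ over a configuration of loops, and $\bar\mu=\int_0^1\mu_t\,dt$. In the Feynman–Kac formula, the long range energy is

$$\frac\varepsilon2\|\chi*(\bar\mu-b)\|^2_{\dot H^{-1}}+\frac\varepsilon2\int_0^1\|\chi*(\mu_t-\bar\mu)\|^2_{\dot H^{-1}}dt.$$

Let $\phi$ be the free field of mean zero plus an independent constant $\phi_0$, uniform on $[0,2\pi/\sqrt\varepsilon]$, and put $\varphi=\sqrt\varepsilon\,\chi*\phi$. Averaging $e^{i\langle\varphi,\bar\mu-b\rangle}$ produces the first term and fixes the particle number at $\int b$.

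The second term is produced by the potential $\sqrt\varepsilon\,\chi*\partial_t\Phi_{0,\infty}$. Along a closed loop its integral equals $-a(\omega)$, where

$$a=\lambda^{-1}\sqrt\varepsilon\,\chi*(A_{0,1}+A),\qquad A=A_{1,\infty}.$$

This is the chain rule when finitely many frequencies in $t$ are kept, and it passes to the limit in probability. Hence

$$e^\Psi=\mathbb E\exp\Big\{\int\Pi_u(d\gamma)\,e^{i\langle\varphi,\gamma\rangle+ia(\gamma)}-\int b(u+i\varphi)\Big\}.$$

With $\Psi_0=\int\Pi_u(d\gamma)-\int bu$, the exponent equals $\Psi_0+\int b(e^{i\varphi}-1-i\varphi)+\sum_XV_X$, where

$$\begin{aligned}V_X={}&\int_{X(\gamma)=X}\Pi_u(d\gamma)\,e^{i\langle\varphi,\gamma\rangle}\big(e^{ia(\gamma)}-1\big)\\&+\int_{X(\gamma)=X}\Pi_u(d\gamma)\big(e^{i\langle\varphi,\gamma\rangle}-1-\langle e^{i\varphi}-1,\gamma\rangle\big)+\int(\varrho_X-b_X)(e^{i\varphi}-1).\end{aligned}\tag{14}$$

Here $\varrho_X(x)dx=\int_{X(\gamma)=X}\Pi_u(d\gamma)\gamma(dx)$. The function $b_X(x)$ is the same density computed in $\mathbb R^3$ with the constant $\mathsf u(b(x))$, from the clusters whose polymer projects onto $X$. Thus $\sum_Xb_X=b$. Each $V_X$ is invariant under $\varphi\to\varphi+2\pi$.

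**The reference field.** Near a well of the cosine, $\phi$ has covariance close to $\mathcal H^{-1}$, where $\mathcal H=-\Delta+\chi m^2\chi$ and $\chi$ acts by convolution. We replace it by a field of finite range.

**Lemma 6.** *There is an isomorphism $S:L^2\to H^1$ of range $\frac1{40}$, depending locally and smoothly on $m^2$, such that $E=S^*\mathcal HS-1$ has a kernel of range $\frac1{10}$ with $C^4$ norm at most $M^{-10}$.*

*Proof.* For constant $m$, consider the symbol $(|k|^2+m^2\widehat\chi(k)^2)^{-1/2}$, where $\widehat\chi(0)=1$. Its derivatives of order $j$ are bounded by $C_j(M+|k|)^{-1-j}$, uniformly in $\delta\le1/M$. Multiply its kernel by a fixed radial cutoff of radius $\frac1{40}$, equal to $1$ near $0$, and call the result $S_m(x)$. By integration by parts, the discarded part is $O(M^{-\infty})$ in the Schwartz space. This proves the lemma for constant $m$.

In general take the kernel $S_{m(x)}(x-y)$. The difference $S_m-S_{m'}$ is a smooth function. Near any point, $S$ and $\mathcal H$ thus differ from the operators with frozen mass by kernels of $C^{10}$ norm at most $C_{M,\delta}\eta$. This gives the bound on $E$. Finally, $S$ is injective and is a compact perturbation of an isomorphism. ∎

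It follows that $\mathcal H^{-1}=S(1+E)^{-1}S^*$. The Gaussian measure with covariance $\mathcal H^{-1}$ is therefore the law of $S\xi$, for white noise $\xi$ weighted by $\det(1+E)^{1/2}e^{-\langle\xi,E\xi\rangle/2}$.

**Heights.** Let $\theta_B$ be $\mathbb 1_B$ smoothed by a radial mollifier of radius $\frac1{10}$. Let $\langle\cdot\rangle_B$ be the average over the central cube of side $\frac12$ in $B$. Choose $0\le\vartheta\in C_c^\infty(-4,4)$, equal to $1$ near $0$, with $\sum_{k\in\mathbb Z}\vartheta(\cdot-2\pi k)=1$.

We insert $1=\sum_h\prod_B\vartheta(\langle\varphi\rangle_B-2\pi h_B)$, where $h$ assigns an integer to each block. We then take $h$ modulo constants and let $\phi_0$ run over $\mathbb R$. In each term we translate the field:

$$\phi=\varepsilon^{-1/2}\widetilde h+\psi,\qquad\widetilde h=2\pi\sum_Bh_B\theta_B,\qquad\psi_\chi=\chi*\psi.$$

Finally we substitute $\psi=S\xi$, and add $-\frac12\langle\xi,\theta_BE\xi\rangle$ to $V_B$. The result is

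$$e^\Psi=e^{\Psi_0+\Psi_1}\,\mathbb E\sum_hP_h\prod_BI_B\prod_Xe^{V_X},\tag{15}$$

where the expectation is over $\xi$, $A_{0,1}$ and $A$, and

$$\begin{aligned}P_h&=\exp\Big(-\frac1{2\varepsilon}\int|\nabla\widetilde h|^2-\frac1{\sqrt\varepsilon}\int\nabla\widetilde h\cdot\nabla\psi-i\int b\,\chi*\widetilde h\Big),\\I_B&=\vartheta\big(\sqrt\varepsilon\langle\psi_\chi\rangle_B\big)\exp\int_Bb\Big(e^{i\varphi}-1-i\sqrt\varepsilon\,\psi_\chi+\frac\varepsilon2\psi_\chi^2\Big),\\e^{\Psi_1}&=\det(1+E)^{1/2}\,\frac{\sqrt\varepsilon}{2\pi}\int_{\mathbb R}d\phi_0\ \mathbb E\,e^{-\frac12\int m^2(\chi*\phi)^2}.\end{aligned}$$

The last expectation is over the free field of mean zero.

Let $|dh|^2$ be the sum of the squared jumps of $h$ across faces, and $|dh|^2_B$ the same sum over the faces touching $B$. The next lemma is the Peierls estimate.

**Lemma 7.** *For $p=1+cM^{-2}$, every $h$ and every polymer $Y$,*

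$$\Big\|P_h\prod_{B\subset Y}I_B\Big\|_{L^p}\le C_{M,\delta}^{|Y|}\,e^{-c|dh|^2/\varepsilon}.$$

*Proof.* First let $\psi\in H^1$, and assume that $t_B=\sqrt\varepsilon\langle\psi_\chi\rangle_B$ lies in $[-4,4]$ for $B\subset Y$. Put

$$\mathcal S(\psi)=\frac12\int|\nabla\phi|^2+\frac12\int_{\Lambda\setminus Y}m^2\psi_\chi^2+\frac1{2\varepsilon}\int_Ym^2(1-\cos\varphi).$$

We have $\langle\varphi\rangle_B=2\pi h_B+t_B$ and $\int|\nabla\varphi|^2\le2\varepsilon\mathcal S$. For $B\subset Y$, Poincaré's inequality gives

$$t_B^2\le C(1-\cos t_B)\le C\int_B\big(1-\cos\varphi+|\nabla\varphi|^2\big).$$

For the other blocks $t_B^2\le C\varepsilon\int_B\psi_\chi^2$. So $\sum t_B^2\le C\varepsilon\mathcal S$. Poincaré's inequality on pairs of blocks then gives $|dh|^2\le C\varepsilon\mathcal S$. In turn $\int(|\nabla\psi|^2+\psi_\chi^2)\le C\mathcal S$. We have shown that, for some $c_1>0$,

$$\mathcal S(\psi)\ge c_1M^{-2}\langle\psi,\mathcal H\psi\rangle+c_1|dh|^2/\varepsilon.\tag{16}$$

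The operator $S^*\chi\mathbb 1_Y\chi S$ has trace at most $C|Y|/\delta$. Consider the span of its eigenvectors with eigenvalue above $M^{-5}$, of $S^*\Delta\widetilde h$, and of the vectors representing the $t_B$ for $B\subset Y$. Its dimension is at most $C_{M,\delta}|Y|+|dh|^2$. Let $\xi'$ be the projection of $\xi$ on this space, $\psi'=S\xi'$, and $y=\chi S(\xi-\xi')$.

Then $P_h$ and the cutoffs depend only on $\xi'$. Moreover $1-\cos\varphi\ge\frac12(1-\cos\varphi')-\frac\varepsilon2y^2$, where $\varphi'$ is formed with $\psi'$. By (16) and Lemma 6,

$$\begin{aligned}\log\Big|P_h\prod_{B\subset Y}I_B\Big|&\le\frac{1+c_1M^{-2}}2\langle\psi',\mathcal H\psi'\rangle-\mathcal S(\psi')+CM^4\int_Yy^2\\&\le\frac{1-cM^{-2}}2\|\xi'\|^2-\frac{c_1}\varepsilon|dh|^2+CM^4\int_Yy^2.\end{aligned}$$

We integrate the $p$-th power explicitly in $\xi'$, and by (F3) in $y$. For small $\varepsilon$ this gives the lemma. ∎

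To estimate $V_X$, define

$$\Xi_B=1+\|\xi\|^2_{H^{-2}(B^*)}+\|A_{0,1}\|^2_{H^{-2}(B^*)}+\delta\int_B\psi_\chi^2.$$

Since $SS^*\le2\mathcal H^{-1}\le C(1-\Delta)^{-1}$, (F3) gives $\mathbb E\,e^{c\Xi_B}\le2$. These variables are independent for disjoint blocks.

**Lemma 8.** *The function $V_X$ is holomorphic in $A$ for $\|\operatorname{Im}A\|_X<1$, and*

$$|V_X|\le M^{-5}(\kappa s_0)^{-|X|}\,\mathcal N_X,\qquad\mathcal N_X:=\sum_{B\subset X}\Big(\Xi_B+\|A\|^2_{L^2(B^*)}+\frac{|dh|_B^2}\varepsilon\Big).$$

*Proof.* The term containing $E$ is at most $CM^{-10}\Xi_B$. We estimate the three terms of (14) by Lemma 5.

In the first term we may cut off $a$ outside $X$. Then $[a]\le C_\delta\sqrt\varepsilon\,\mathcal N_X$ and $\tau[\operatorname{Im}a]\le1$. Using $|e^{iy}-1|\le|y|e^{|\operatorname{Im}y|}$, we obtain holomorphy and the bound

$$C_{M,\delta}\,\tau\varepsilon^{-1/2}|X|s^{-|X|}\mathcal N_X.$$

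Consider the second term with $|\gamma|\ge2$. If no jump of $h$ touches $X$, then $\varphi=\sqrt\varepsilon\psi_\chi$ modulo $2\pi$ on $X$, and the integrand is at most $\varepsilon|\gamma|\langle\psi_\chi^2,\gamma\rangle$. Otherwise it is at most $4|\gamma|$, and $\mathcal N_X\ge1/\varepsilon$. In both cases the contribution is at most

$$CM^4\delta|X|s^{-|X|}\mathcal N_X.$$

For $|\gamma|=1$, the integrand is bounded by the oscillation of $\varphi$ on the loop. This is at most the diameter of the loop times $C_{M,\delta}\sqrt\varepsilon\,\mathcal N_X$, so we get the same bound as for the first term.

In the third term, $|u-\mathsf u(b(x))|\le C\eta|X|$ on $X$, for each $x\in X$. If $|X|<n/3$, the torus and $\mathbb R^3$ give the same clusters, and this term is at most $CM^2\varepsilon^{-1}\eta|X|^2s^{-|X|}$. If $|X|\ge n/3$, it is at most $CM^2\varepsilon^{-1}|X|s^{-|X|}$.

With our order of the parameters, all these bounds are small enough. ∎

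### 4.4. Reduction to a dipole gas

Let $\Sigma(h)$ be the union of the blocks touching a jump of $h$. The jumps inside one component of $\Sigma(h)$ form a closed integer 1-form. It is the differential of a height function unless it has a nonzero sum along one of the three coordinate circles of blocks through the origin.

If some component has such a nonzero sum, we add these three circles to $\Sigma(h)$. This joins all such components. Each of them has at least $n^2$ jumps, so we still have $|\Sigma(h)|\le C|dh|^2$.

With this convention, the height functions with $\Sigma(h)\subset U$ are exactly the sums of one height function for each component of $U$, chosen independently. We normalize the height function of a component to vanish outside its bounding box if its diameter is less than $n/3$, and at a fixed block otherwise. When $\int b\in\mathbb N$, the normalization does not affect $P_h$.

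For connected $U$, define

$$K(U,A)=\mathbb E\sum_{h,Y,\mathcal X}P_h\prod_{B\subset Y}(I_B-1)\prod_{X\in\mathcal X}(e^{V_X}-1).\tag{17}$$

Here $\mathcal X$ is a set of connected polymers, the sum is restricted by $\Sigma(h)\cup Y\cup\bigcup\mathcal X=U$, and the expectation is over $\xi$ and $A_{0,1}$.

Near one component, the height functions of the others shift $\varphi$ by a constant in $2\pi\mathbb Z$. The fields near different components are independent. Hence, for $\int b\in\mathbb N$, (15) becomes

$$e^\Psi=e^{\Psi_0+\Psi_1}\,\mathbb E\,Z^K_\Lambda(A_{1,\infty}).\tag{18}$$

**Lemma 9.** *Formula (17) defines an activity with $\|K\|\le r/4$. The map $w\mapsto K$ is $C^\infty$ on $\mathcal D$, with derivatives bounded uniformly in $n$.*

*Proof.* Invariance under time translations is inherited from the loop measure and the law of $A_{0,1}$. Fix $h$, $Y$ and $W=\bigcup\mathcal X$. Since $1+z(e^y-1)\le e^{zy}$ for $z\ge1$ and $y\ge0$, Lemma 8 gives

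$$\sum_{\bigcup\mathcal X=W}\ \prod_{X\in\mathcal X}|e^{V_X}-1|\le s_0^{-|W|}\exp\sum_{X\subset W}s_0^{|X|}|V_X|\le s_0^{-|W|}e^{M^{-5}\mathcal N_W}.$$

We also have $|I_B-1|\le(1+|I_B|)\min(1,|I_B-1|)$. We apply Hölder's inequality with exponents $p,2p',2p'$, where $p'\le CM^2$, to the following three factors.

1. By Lemma 7, $P_h\prod_{B\subset Y}(1+|I_B|)$ has norm at most $C_{M,\delta}^{|Y|}e^{-c|dh|^2/\varepsilon}$.

2. For $B\not\subset\Sigma(h)$, the exponent in $I_B$ is at most $CM^2\sqrt\varepsilon\int_B|\psi_\chi|^3$ in modulus. So $I_B\to1$ in probability as $\varepsilon\to0$, uniformly. The blocks split into 27 families of disjoint ones. By independence, $\prod_{B\subset Y}\min(1,|I_B-1|)$ has norm at most $o(1)^{|Y\setminus\Sigma(h)|}$.

3. By the same splitting, $e^{M^{-5}\mathcal N_W}$ has norm at most $2^{|W|}e^{CM^{-5}|dh|^2/\varepsilon}\,\Omega(U,A)^{1/2}$.

For small $\varepsilon$, the factor $e^{-c|dh|^2/\varepsilon}$ absorbs the loss in the third bound, the constants from $Y\cap\Sigma(h)$, and the sum over the $h$ with given $\Sigma(h)$. It leaves a factor $s_0^{-|\Sigma(h)|}$. There are at most $8^{|U|}$ choices of $(\Sigma(h),Y,W)$. Therefore

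$$|K(U,A)|\le(16/s_0)^{|U|}\Omega(U,A)^{1/2}.$$

A derivative of order $j$ in $w$ acts on at most $j$ factors in (17). It removes their smallness, which costs a constant for $I_B-1$, while the derivatives of $V_X$ retain the decay in $|X|$ of Lemma 8. It also inserts a polynomial in $\mathcal N_U$, with coefficients depending on $j,M,\delta,\varepsilon$. For the phase in $P_h$ we use here that $\int|\widetilde h|\le C|U|^3|dh|^2$. Lemma 7 still applies, since derivatives of $\vartheta$ have the same support. The polynomial is bounded by a constant times $e^{M^{-5}\mathcal N_U}$, so the same estimate holds with $32/s_0$ in place of $16/s_0$, up to a constant. We may assume $r\le1$, so that $32/s_0\le1/\kappa$. ∎

For $U$ of diameter less than $n/3$, the activity $K(U)$ depends only on $w$ in the bounding box of $U^*$. It does not involve $n$ and is covariant under the lattice symmetries. For every $U$, it depends on $\sigma$ only through $\sigma\mathbb 1_U$.

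### 4.5. Proof of Proposition 1

From here on, constants may depend on $T$, $\rho_0$ and $n_*$. We claim that

$$\Psi=\text{const}\cdot n^3+\sum_{j=0}^J\sum_{k\ge1}\ \sum_{B\subset\Lambda/R^j}c_{j,k}(B,w)+c_*(w)+O(\log n),\tag{19}$$

where the last term does not depend on $w$, and:

- every derivative of $c_{j,k}(B,\cdot)$ on $\mathcal D$ is $O(2^{-k})$, and every derivative of $c_*$ is $O(1)$;
- if $kR^j\le n/20$, then $c_{j,k}(B,w)$ depends only on $w$ within distance $2kR^j$ of $R^jB$, does not involve $n$, and is covariant under the lattice symmetries.

For $j\ge1$ we take $c_{j,k}(B)=k^{-1}\sum_{U\supset B,\,|U|=k}c_j(U)$, and use (18), Theorem 3, Lemma 9 and Cauchy's estimates.

The terms with $j=0$ come from $\Psi_0$ and $\Psi_1$. For $\Psi_0$, group the clusters by $|X(\gamma)|$ and use Lemma 5. For $\Psi_1$, interpolate linearly, with a parameter $z$, from $m_0^2=2M^2$ to $m^2$. This gives

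$$\begin{aligned}2\Psi_1={}&\operatorname{Tr}\log(1+E)-\int_0^1\operatorname{Tr}\big[(m^2-m_0^2)\chi S_z(1+E_z)^{-1}S_z^*\chi\big]dz\\&-\sum_{0\ne k\in\frac{2\pi}n\mathbb Z^3}\log\Big(1+\frac{m_0^2\widehat\chi(k)^2}{|k|^2}\Big)+O(\log n).\end{aligned}$$

The last sum is $\text{const}\cdot n^3+O(\log n)$, by a dyadic decomposition around its logarithmic singularity. In the traces we insert $\sum_B\mathbb 1_B$ and expand in powers of $E$, which is small and has finite range. This proves (19). Since $\Psi$ is real, we may replace all terms by their real parts.

Now let $w$ be slowly varying, so that $w\in\mathcal D$ for large $n$. Let $x_B$ be the center of $R^jB$. We expand $c_{j,k}(B,\cdot)$ around the constant function $w(x_B)$, and $w$ around $x_B$. By cubic symmetry, the first order term vanishes and

$$c_{j,k}(B,w)=\Big(\alpha(w)+\sum_i\alpha_i(w)\Delta w_i+\sum_{i,i'}\alpha_{ii'}(w)\nabla w_i\cdot\nabla w_{i'}\Big)(x_B)+O\Big(2^{-k}\frac{k^3R^{3j}}{n^3}\Big).$$

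The coefficients are smooth and independent of $n$. Together with their derivatives, $\alpha$ is $O(2^{-k})$ and $\alpha_i,\alpha_{ii'}$ are $O(2^{-k}k^2R^{2j})$.

There are $n^3R^{-3j}$ blocks at scale $j$, so the remainders contribute $O(1)$ per scale. The main terms are Riemann sums of smooth periodic functions, and replacing them by integrals also costs $O(1)$ per scale. Scale $j$ then contributes $O(R^{-3j})$ to the local coefficient and $O(R^{-j})$ to the gradient coefficients. These series converge. The terms with $kR^j>n/20$ or $j>J$ contribute $O(1)$, both in (19) and in the series. Integrating $\Delta w_i$ by parts gives (12). The same argument applies to the derivative in $\sigma$.

The coefficients might so far depend on the rational number $\ell$. Given two values $\ell,\ell'$ and a profile with $\int_{\mathbb T_1}b(L\,\cdot)$ rational, take $L=L_*R^J$. For a suitable fixed integer $L_*$, both expansions apply to the same number $\Psi$. Letting $J\to\infty$ shows that their terms of order $L^3$ and $L$ agree. By continuity this holds for all profiles, so one set of coefficients serves for every $\ell$.

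Finally, by translation invariance,

$$\int\sigma(x)(\rho_b-b)(x+y)\,dx$$

is the derivative of $\Psi$ in the direction $\sigma$ at $w=(b(\cdot+y),0)$. By (19), all derivatives of $\Psi$ are $O(n^3)$. Differentiating in $y$ and taking the supremum over $\|\sigma\|_\infty\le1$ gives $\|\nabla^k(\rho_b-b)\|_{L^1}\le C_kn^{3-k}$. By Sobolev's inequality, $\rho_b$ is slowly varying. ∎

### 4.6. Proof of Theorem 2

We return to the original units and choose $\mathcal I\supset[\rho_-,\rho_+]$.

**Step 1. Choice of the background.** Differentiating (12) at $\sigma=0$ gives, with smooth functions $\beta_0,\beta_1,\beta_2$,

$$\int\sigma(\rho_b-b)=\int\Big(\sigma\beta_0(b)+\sigma\beta_1(b)|\nabla b|^2+\beta_2(b)\nabla b\cdot\nabla\sigma\Big)+O(\log L).$$

The left side vanishes for $\sigma=1$ and every $b$. Letting $L\to\infty$, we conclude that $\beta_0=\beta_1=0$. Let $\mathcal A$ be a primitive of $\beta_2$.

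Given a slowly varying density $\rho$ on $\mathbb T_L$ with $\int\rho=N$, we choose

$$b=\rho+\Delta\mathcal A(\rho),\qquad u=\mathsf u(b).$$

Then $\int b=N$ and

$$\int\sigma(\rho_b-\rho)=O(\log L)\qquad\text{for all slowly varying }\sigma.\tag{20}$$

So $(\rho_b-\rho)(L\,\cdot)$ is $O(L^{-3}\log L)$ in some negative Sobolev space. It is also bounded in $C^\infty$. By interpolation,

$$\rho_b-\rho=\mathcal O(L^{-5/2}).\tag{21}$$

**Step 2. Lower bound.** For densities $\rho'$ of mass $N$, put

$$\mathcal E(\rho')=F_T(\rho')-D^\sharp(\rho')+\frac N2G^\sharp(0),\qquad\mathcal E_b(\rho')=-T\Psi(b,u)-D^\sharp(\rho'-b)+T\int u(\rho'-b).$$

By the Gibbs variational principle, $\mathcal E-\mathcal E_b$ is non-negative and vanishes at $\rho_b$. It is convex, since it differs from $F_T$ by an affine function.

We have $\rho-b=-\Delta\mathcal A(\rho)$. Up to errors $O(1/L)$,

$$D^\sharp(\rho-b)=2\pi\int\beta_2(\rho)^2|\nabla\rho|^2,\qquad\int u(\rho-b)=\int\mathsf u'(\rho)\beta_2(\rho)|\nabla\rho|^2,$$

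$$\int\mathsf p(b,0)=\int\mathsf p(\rho,0)-\int\partial_1^2\mathsf p(\rho,0)\,\beta_2(\rho)|\nabla\rho|^2,$$

and $b$ may be replaced by $\rho$ in the gradient term of (12). Hence there are smooth functions $\widetilde f,\widetilde g$ on $\mathcal I$ such that

$$\mathcal E(\rho)\ge\mathcal E_b(\rho)=\mathcal J(\rho)+O(\log L),\qquad\mathcal J(\rho):=\int\widetilde f(\rho)+\int\widetilde g(\rho)|\nabla\rho|^2.\tag{22}$$

**Step 3. Upper bound.** The Gibbs state does not have exactly the density $\rho$. We correct it by a convex combination, as in [21, Lemma 3], and then iterate. Define $\rho'$ by

$$\rho=(1-L^{-1/2})\rho_b+L^{-1/2}\rho'.$$

By (21), $\rho'=\rho+\mathcal O(L^{-2})$ is again an admissible slowly varying density. By convexity,

$$(\mathcal E-\mathcal E_b)(\rho)\le L^{-1/2}(\mathcal E-\mathcal E_b)(\rho').$$

Along the segment from $\rho$ to $\rho'$, the functional derivative of $\mathcal J-\mathcal E_b$ is slowly varying. For the Coulomb term, this holds because the segment stays within $\mathcal O(L^{-2})$ of $b$. So (20) and (22) give $(\mathcal J-\mathcal E_b)(\rho')=O(L^{1/2}\log L)$. We obtain

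$$(\mathcal E-\mathcal J)(\rho)\le C\log L+L^{-1/2}(\mathcal E-\mathcal J)(\rho').\tag{23}$$

Every admissible density also satisfies the crude bound $\mathcal E-\mathcal J\le CL^9$. To see this, use the Slater determinant [16, 22] with orbitals

$$\sqrt{\rho(x)/N}\,\exp\Big(\frac{2\pi ik}N\int_{0<y_1<x_1}\rho(y)\,dy\Big),\qquad1\le k\le N.$$

It has density $\rho$, kinetic energy $O(N^3)$, and a pair density bounded by $\rho\otimes\rho$. Applying (23) eighteen times now gives $\mathcal E(\rho)\le\mathcal J(\rho)+C\log L$.

**Step 4. Conclusion.** Since $v$ is radial and has compact support,

$$D(\rho)-D^\sharp(\rho)=\frac12\int v\int\rho^2-\frac1{12}\int|x|^2v\int|\nabla\rho|^2+O(1/L).$$

Together with $\mathcal E(\rho)=\mathcal J(\rho)+O(\log L)$, this proves (5) with smooth functions $f_T,g_T$ on $\mathcal I$. The asymptotics (5) determine these functions. Those obtained for different $\rho_0$ and $\Theta$ therefore agree on their common domains. ∎

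### 4.7. Proof of Theorem 1

The bound (3) is (5) for constant profiles. For (4), take $b$ constant and work in units of $\ell$. We may assume that $u_i$ is supported in one block $B_i$, that the two blocks are at distance $d$, and that $d$ is large. Let $\partial_i$ be the derivative in the direction $\sigma=u_i$. We have to bound $\partial_1\partial_2\Psi$.

The term $\Psi_1$ does not contribute, and $\Psi_0$ contributes $O(2^{-d})$ by Lemma 5. The activity $\partial_iK$ is supported on the polymers containing $B_i$. By (11) and the chain rule,

$$\|\partial_iK_j\|\le CR^{-11j/4},\qquad\|\partial_1\partial_2K_{j+1}\|\le R^{-11/4}\|\partial_1\partial_2K_j\|+CR^{-11j/2}.\tag{24}$$

The derivatives $\partial_1\partial_2K_j$ and $\partial_1\partial_2c_j$ vanish on polymers with fewer than $dR^{-j}$ blocks. By (8), for $j\ge1$,

$$\|\partial_1\partial_2K_j\|+\sum_U|\partial_1\partial_2c_j(U)|\le C\kappa^{-dR^{-j}}.$$

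We use this as long as $R^j\le d^{10/11}$. For larger $j$ we use (24) together with

$$\sum_U|\partial_1\partial_2c_{j+1}(U)|\le C\big(\|\partial_1\partial_2K_j\|+\|\partial_1K_j\|\,\|\partial_2K_j\|\big),$$

and the same bound for $c_*$ at $j=J$. The sum over all scales is at most $C(d^{10/11})^{-11/2}=Cd^{-5}$. ∎
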